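\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,a4}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}

\begin{document}

\title[Reconstruction on arbitrary manifolds]{Reconstruction and stability in the Calder\'on problem on arbitrary Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every given compact smooth Riemannian manifold of dimension $n\ge 3$, a complex potential $q\in L^p$, $p>2n/3$, can be reconstructed from the Dirichlet--to--Neumann map of $-\Delta_g+q$. No product structure and no ray transform are involved. Each approximation to $q$ is obtained from finitely many measurements by a minimization over a finite set, and the error decays at a logarithmic rate. We also obtain logarithmic stability and the density of products of solutions. The proof combines a Hartogs type continuation of kernels, carried out modulo exponentially small errors, with a Gaussian $L^2$ estimate near the diagonal, in a conformal metric of negative curvature.
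\end{abstract}

\maketitle

\section{Introduction and statement of results}

Throughout the paper, $(M,g)$ is a compact connected smooth Riemannian manifold of dimension $n\ge3$, whose boundary is smooth and nonempty, and $\Delta=\Delta_g$. The Dirichlet--to--Neumann map $\Lambda_{g,0}$ sends the boundary value of a harmonic function to its outer normal derivative. In the anisotropic Calder\'on problem in a fixed conformal class, $g$ is known, and one wishes to find a positive function $c$ from $\Lambda_{cg,0}$.

For smooth metrics, this problem has mostly been studied on conformally transversally anisotropic (CTA) manifolds. These are conformal to a compact domain in a cylinder $\mathbb R\times M_0$ with a product metric, and they are called admissible when $M_0$ is simple. Uniqueness was proved in \cite{DKSU} on admissible manifolds, and in \cite{DKLS} when the geodesic ray transform on $M_0$ is injective. The first of these results was made constructive in \cite{KSU}. The second was made constructive by Feizmohammadi, Krupchyk, Oksanen, and Uhlmann \cite{FKOU}, who reconstruct a conformal factor, or a continuous potential, on a CTA manifold whose transversal ray transform is constructively invertible.

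The uniqueness theory has recently moved beyond this setting. According to the preprint \cite{OAI}, any smooth metric is determined up to isometry by measurements on an open part of the boundary. Chen, Jiang, Liu, and Tao \cite{CJLT} prove uniqueness for smooth real potentials on any given manifold. These theorems concern smooth coefficients and provide no stability estimate or rate of reconstruction. As observed in \cite{BLU}, the approach of \cite{OAI} does not appear to yield the density of products of solutions either. Such density is proved in \cite{BLU} for analytic backgrounds.

The purpose of this paper is to remove both geometric hypotheses from the results of \cite{FKOU}, and to make them quantitative. We begin with the conformal factor.

\begin{thm}\label{thm_1}
Let $(M,g)$ be given and let $0<c\in C^\infty(M)$. Then $c$ can be reconstructed from $\Lambda_{cg,0}$.
\end{thm}

This is a consequence of a result for the Schr\"odinger equation. Fix $p>2n/3$, and let $q\in L^p(M;\mathbb C)$ be such that $0$ is not a Dirichlet eigenvalue of $-\Delta+q$. The map $\Lambda_{g,q}:H^{1/2}(\p M)\to H^{-1/2}(\p M)$ is defined by the bilinear pairing
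\[
\langle\Lambda_{g,q}(u|_{\p M}),v|_{\p M}\rangle=\int_M(\langle du,dv\rangle_g+quv)\,dV_g,
\]
where $u,v\in H^1(M)$ and $(-\Delta+q)u=0$. We write $\|\cdot\|_*$ for the norm of operators from $H^{1/2}(\p M)$ to $H^{-1/2}(\p M)$, and $\pi_N$ for the spectral projection of $-\Delta_{\p M}$ onto $[0,N^2]$. We also set
\[
\|f\|_{-2}=\sup\Big\{\Big|\int_Mfa\,dV_g\Big|:\ \|a\|_{H^2(M)}\le1\Big\}.
\]
The main result is the following.

\begin{thm}\label{thm_2}
Let $(M,g)$ and $p>2n/3$ be given. Let $q\in L^p(M;\mathbb C)$, and suppose that $0$ is not a Dirichlet eigenvalue of $-\Delta+q$. The rule \eqref{eq_rule} below produces from the finite matrix $\pi_N\Lambda_{g,q}\pi_N$ a step function $q_N$ such that
\[
\|q_N\|_{L^p}\le C,\qquad \|q_N-q\|_{-2}\le C(\log N)^{-1/4},\qquad N\ge2.
\]
Here $C$ depends on $M,g,p,q$, but the rule uses no a priori bound for $q$. The same conclusion holds if the matrix is known only up to an error of norm at most $1/N$.
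\end{thm}

\begin{thm}\label{thm_3}
Let $p>2n/3$ and $\|q_j\|_{L^p(M)}\le R$, and suppose that $0$ is not a Dirichlet eigenvalue of $-\Delta+q_j$, $j=1,2$. If $0<\eta\le1/2$ and $\|\Lambda_{g,q_1}-\Lambda_{g,q_2}\|_*\le\eta$, then
\[
\|q_1-q_2\|_{-2}\le C|\log\eta|^{-1/4},\qquad C=C(M,g,p,R).
\]
\end{thm}

All three theorems rest on a quantitative density result, in which $f$ need not be related to the potentials.

\begin{thm}\label{thm_4}
Let $p>2n/3$, $\|q_j\|_{L^p(M)}\le R$, $\|f\|_{L^2(M)}\le1$, and $0<\eta\le1/2$. Suppose that
\begin{equation}\label{eq_hyp}
\Big|\int_Mfu_1u_2\,dV_g\Big|\le\eta\|u_1\|_{H^2(M)}\|u_2\|_{H^2(M)}
\end{equation}
whenever $u_j\in(H^2\cap L^\infty)(M)$ and $(-\Delta+q_j)u_j=0$. Then
\[
\|f\|_{-2}\le C|\log\eta|^{-1/4},\qquad C=C(M,g,p,R).
\]
In particular, the products $u_1u_2$ span a dense subspace of $L^2(M)$.
\end{thm}

\begin{rem}
Theorem \ref{thm_3} extends the uniqueness theorem of \cite{CJLT} to complex unbounded potentials and adds stability. Logarithmic stability goes back to \cite{Al} in the Euclidean case, where a logarithmic modulus cannot be avoided \cite{Ma}. On manifolds, a double logarithmic estimate is known in the admissible case \cite{CS}; see \cite{DKN} for another special geometry. With $q_1=q_2$, Theorem \ref{thm_4} solves the linearized problem for potentials, with full data, on every smooth manifold of dimension $n\ge3$.
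\end{rem}

\begin{rem}
We do not treat local data, which are allowed in \cite{OAI} and \cite{BLU}. Nor do we reach the exponent $p=n/2$, for which uniqueness is known on admissible manifolds \cite{DKS}.
\end{rem}

Let us describe the proof of Theorem \ref{thm_4}. We embed $M$ in a closed manifold $X$, and let $P_1=-\Delta_x+q_1(x)$ and $P_2=-\Delta_y+q_2(y)$ act on $X\times X$. If $G_2$ is the Green function of $P_2$, then \eqref{eq_hyp} gives an approximate solution of the system
\[
P_1K=f(x)G_2(x,y),\qquad P_2K=0,
\]
defined when $x$ or $y$ lies in a ball outside $M$. We first continue $K$ to the complement of the diagonal. This allows us to write a regularization of $f(x)\delta_x(y)$ at scale $\eps$ as $P_1b_1+P_2b_2$, with $b$ supported in a thin tube about the diagonal. We then replace $b$ by the solution of least norm for the weight $e^{\tau d(x,y)^2/2}$, $\tau\sim\eps^{-2}$, and show that this gains a factor $\eps$. Negative curvature is needed here, and a conformal change provides it outside a small ball.

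The idea of continuing a kernel that solves one elliptic equation in each variable is taken from \cite{OAI} and \cite{CJLT}. Proposition \ref{prop_cross} and Lemma \ref{lem_Levi} are variants, for approximate solutions and rough potentials, of their extension lemmas; see \cite[Section 3]{CJLT}. Those works alternate continuation with local recovery of the coefficients, by estimates on shrinking spheres. Here the continuation is completed before anything is known about $f$, and one global estimate finishes the proof. We also borrow from Ehrenpreis's proof of the Hartogs theorem \cite{Eh} and from H\"ormander's $L^2$ method \cite{Ho}. Working modulo exponentially small terms follows the practice of \cite{Sj}.

Our reconstruction is of a different kind from those of \cite{Na}, \cite{NS}, \cite{KSU}, \cite{FKOU}. They solve a linear boundary integral equation, whereas we search a large finite set, and we do not claim that this is efficient. The substance lies in the error bound. Its constant comes from a compactness argument, but is not needed to run the procedure.

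Section \ref{sec_cont} contains the continuation theorem and Section \ref{sec_Gauss} the Gaussian estimate. Theorem \ref{thm_4} is proved in Section \ref{sec_4}, and the other theorems in Section \ref{sec_5}. Appendix \ref{app} deals with Green functions and with the boundary values of a conformal factor.

\section{Continuation of kernels to the complement of the diagonal}\label{sec_cont}

Let $(X,g)$ be a closed connected manifold of dimension $n\ge3$, let $\|q_j\|_{L^p(X)}\le R$, and let $P_j=-\Delta+q_j$. We may assume that $p\le n$, so that $s:=n/p\in[1,3/2)$. By Sobolev embedding, duality, and interpolation,
\begin{equation}\label{eq_q}
\|q_ju\|_{H^{a-s}}\le CR\|u\|_{H^a},\qquad 0\le a\le s.
\end{equation}
Thus $q_j$ is a lower order term. Interior $H^2$ regularity and Caccioppoli's inequality hold with constants depending on $q_j$ only through $R$. Norms and inner products without subscripts are those of $L^2$.

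For real $\phi$, let $A=e^{-\phi}\Delta e^\phi$, so that $A^*=e^\phi\Delta e^{-\phi}$. Integration by parts gives, for real $u\in C_0^\infty$,
\begin{align}
\|A^*u\|^2-\|Au\|^2&=\int 8\nabla^2\phi(\nabla u,\nabla u)+\big(8\nabla^2\phi(\nabla\phi,\nabla\phi)-2\Delta^2\phi\big)u^2,\label{eq_comm}\\
(Au,u)&=\|u\nabla\phi\|^2-\|\nabla u\|^2.\label{eq_energy}
\end{align}

We call a smooth function $\psi$ a \emph{weight} on a compact set if, near that set, $d\psi\ne0$ and $\psi$ has positive definite Hessian for some metric conformal to $g$. If $\psi$ is a weight on $\ov\Omega$, then for $\tau\ge\tau_0$,
\begin{equation}\label{eq_Carl}
\tau^{3/2-a}\|e^{\tau\psi}u\|_{H^a}\le C\|e^{\tau\psi}P_ju\|,\qquad u\in H_0^2(\Omega),\quad 0\le a\le2.
\end{equation}
Indeed, for the Laplacian of the conformal metric, \eqref{eq_comm} gives the cases $a=0,1$, ellipticity gives $a=2$, and interpolation gives the rest. Passing to $P_j$ introduces a positive factor, a smooth first order term, and $q_j$. The last two are absorbed, since $s<3/2$.

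\begin{lem}\label{lem_conf}
Let $d\psi\ne0$ on a compact set $Y$. There is a metric conformal to $g$ which has negative sectional curvature on $Y$, and for which $e^{\kappa\psi}$ has positive definite Hessian on $Y$ when $\kappa$ is large.
\end{lem}

\begin{proof}
For $\tilde g=e^{2\sigma}g$ and a tangent plane $\Pi$,
\begin{equation}\label{eq_sec}
e^{2\sigma}\sec_{\tilde g}(\Pi)=\sec_g(\Pi)-\operatorname{tr}_\Pi\nabla^2\sigma-|\nabla_{\Pi^\perp}\sigma|^2.
\end{equation}
We may assume $\psi\ge0$. For $\sigma=e^{\lambda\psi}$, the right hand side is at most $C+C\lambda\sigma-\lambda^2\sigma|d\psi|^2$, which is negative for large $\lambda$. The $\tilde g$--Hessian of $\psi$ equals $\nabla^2\psi+\lambda\sigma|d\psi|^2g$ on $\ker d\psi$, so it is positive there for large $\lambda$. It remains to take $\kappa$ large.
\end{proof}

As in \cite{FI}, we obtain functions to which the lemma applies by moving the critical points of a Morse function to prescribed places with a diffeomorphism.

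On $X\times X$, the operator $P_1$ acts in $x$ and $P_2$ acts in $y$, so they commute. Let $H^{a,b}=H^a\otimes H^b$ be the Hilbert tensor product, and let $\cZ=\{(x,y):x\ne y\}$. In the rest of this section the potentials and kernels depend on a parameter $h$, which runs through a sequence tending to $0$. A family is \emph{negligible} in $H^{a,b}_{\rm loc}$ if near each point its norm is $\cO(e^{-c/h})$ for some $c>0$. We fix a bounded family $\alpha$ in $H^{0,2}_{\rm loc}(\cZ)$ with $P_2\alpha=0$.

\begin{defn}
A solution on an open set $U\subset\cZ$ is a bounded family $K$ in $H^{2,2}_{\rm loc}(U)$ such that $P_1K-\alpha$ is negligible in $H^{0,2}_{\rm loc}(U)$ and $P_2K$ is negligible in $H^{2,0}_{\rm loc}(U)$. Two solutions agree if their difference is negligible in $H^{2,2}_{\rm loc}$.
\end{defn}

By elliptic estimates, first in $y$ and then in $x$, two solutions agree as soon as their difference is negligible in $L^2_{\rm loc}$. Solutions that agree on overlaps can be glued by a locally finite partition of unity.

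\begin{lem}\label{lem_ucp}
Two solutions on a connected open set $U$ that agree near one point agree on $U$.
\end{lem}

\begin{proof}
Let $K$ be the difference, so that $K$ is bounded and $P_1K$, $P_2K$ are negligible. Suppose that $K$ is negligible on $B'\times V$, where $B'\Subset B$ are concentric coordinate balls and $B\times V\Subset U$. On an annulus, $e^{-\kappa|x|}$ is a weight for large $\kappa$. Apply \eqref{eq_Carl} to $\theta(x)K$, where the cutoff $\theta$ rises from $0$ to $1$ inside $B'$ and returns to $0$ close to $\p B$, and integrate in $y$. Taking $\tau=c/h$ with $c$ small shows that $K$ is negligible on $B\times V$. The same argument works in $y$, and the claim follows by connectedness.
\end{proof}

\begin{prop}\label{prop_cross}
Let $\Omega_1,\Omega_2\subset X$ be open sets with disjoint closures, let $\psi_j$ be a weight on $\ov\Omega_j$, and define $\Phi=\psi_1(x)+\psi_2(y)$ on $\Omega=\Omega_1\times\Omega_2$. Let $a<b$. Let $S\subset\{\Phi<b\}$ be relatively closed in $\Omega$, with $S\cap\{\Phi\ge a\}$ compact. If $K$ is a solution on $\Omega\setminus S$, then there is a solution on $\{\Phi>a\}$ which agrees with $K$ on $\{\Phi>b\}$.
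\end{prop}

\begin{proof}
Take $\chi\in C_0^\infty(\{\Phi<b\})$ equal to $1$ near $S\cap\{\Phi\ge a\}$. Then $K_0=(1-\chi)K$ is defined outside $S'=S\cap\supp(1-\chi)\subset\{\Phi<a\}$. Take $\theta\in C_0^\infty(\{\Phi<b\}\setminus S')$ equal to $1$ near $\supp\chi\cap\{\Phi\ge a\}$, and set
\[
\beta_1=\theta(\alpha-P_1K_0),\qquad\beta_2=-\theta P_2K_0,\qquad\mu=P_2\beta_1-P_1\beta_2.
\]
These families are bounded in $L^2\otimes H^2_0$, $H^2_0\otimes L^2$, and $L^2$, respectively. Since $P_2\alpha=0$, $\mu$ consists of commutators with $\theta$. The compact set $\supp d\theta\cap\{\Phi\ge a\}$ does not meet $\supp\chi$, so $\mu$ is exponentially small in $L^2(\{\Phi\ge a\})$. Hence, for some $c>0$,
\[
\|e^{\tau\Phi}\mu\|\le Ce^{\tau a},\qquad\tau_0\le\tau\le c/h.
\]

We now use orthogonal projections, in the manner of \cite{NS}. By \eqref{eq_Carl}, $P_j$ is injective on $H_0^2(\Omega_j)$ and has closed range. Let $1-\Pi_j$ be the orthogonal projection onto this range for the norm $\|e^{\tau\psi_j}\cdot\|$, and define $\cG_j:L^2(\Omega_j)\to H^2_0(\Omega_j)$ by $P_j\cG_j=1-\Pi_j$. Then $\cG_jP_j=1$ and $\Pi_jP_j=0$ on $H_0^2(\Omega_j)$. Operators with different indices commute, so $F_\tau=\cG_1\beta_1$ satisfies
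\[
\beta_1-P_1F_\tau=\Pi_1\beta_1=\cG_2\Pi_1\mu,\qquad\beta_2-P_2F_\tau=-\cG_1\mu.
\]
By \eqref{eq_Carl},
\begin{equation}\label{eq_res}
\|e^{\tau\Phi}(\beta_1-P_1F_\tau)\|_{H^{0,2}}+\|e^{\tau\Phi}(\beta_2-P_2F_\tau)\|_{H^{2,0}}\le C\tau^{1/2}e^{\tau a}.
\end{equation}
Applying \eqref{eq_Carl} once more gives $\|e^{\tau\Phi}(F_{\tau+1}-F_\tau)\|_{H^{2,2}}\le C\tau e^{\tau a}$. Summing over integers $\tau$, we see that $F=F_{\lfloor c/h\rfloor}$ is bounded in $H^{2,2}_{\rm loc}(\{\Phi>a\})$. By \eqref{eq_res} and the choice of $\theta$, $K_0+F$ is a solution on $\{\Phi>a\}$. Finally, $\|e^{\tau\Phi}F_\tau\|_{H^{2,2}}\le C\tau^3e^{\tau b}$, so $F$ is negligible on $\{\Phi>b\}$, where $K_0=K$.
\end{proof}

\begin{lem}\label{lem_Levi}
Let $F$ be a smooth real function near $z\in\cZ$, with $F(z)=0$, $d_xF(z)\ne0$, and $d_yF(z)\ne0$. Suppose that for some metric $\tilde g$ conformal to $g$, the $\tilde g\oplus\tilde g$--Hessian of $F$ is positive definite on $\ker dF(z)$. Then any solution defined on $\{F>0\}$ near $z$ extends to a neighborhood of $z$.
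\end{lem}

\begin{proof}
Replacing $F$ by $e^{\kappa F}-1$, we may assume that the full Hessian is positive definite. In $\tilde g$--normal coordinates on the two factors, centered at $z$, put
\[
\psi_1=d_xF(z)\cdot x+c|x|^2,\qquad\psi_2=d_yF(z)\cdot y+c|y|^2.
\]
These are weights near $0$, and $F\ge\Phi+c(|x|^2+|y|^2)$ near $z$ if $c>0$ is small. Let $\Omega_j$ be a small ball in a coordinate system having $\psi_j$ as its first coordinate. Apply Proposition \ref{prop_cross} with $S=\{F\le0\}$ and with $a<0<b$ close to $0$. By Lemma \ref{lem_ucp}, the new solution agrees with the old one on the convex set $\{\Phi>0\}$, and therefore on $\{F>0\}$ near $z$.
\end{proof}

For an open set $W\subset X$, let $\cU(W)=\{(x,y)\in\cZ:x\in W\text{ or }y\in W\}$.

\begin{thm}\label{thm_cont}
Let $E\subset X$ be a coordinate ball. Every solution $K$ on $\cU(E)$ extends to a solution on $\cZ$.
\end{thm}

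\begin{proof}
Removing the diagonal does not disconnect a connected open subset of $X\times X$. By Lemma \ref{lem_ucp} and Zorn's lemma, there is a maximal connected open set $W\supset E$ such that $K$ extends to $\cU(W)$. Suppose that $D=X\setminus W$ is not empty.

Choose a small ball in $W$ whose closure meets $D$ at exactly one point $x_0$, and apply Lemma \ref{lem_conf} to a defining function of this ball. We get a conformal metric $g_0$, a small convex $g_0$--ball $\mathcal B$ with center $x_0$, and a function $\ell$, with the following properties. On $\ov{\mathcal B}$, the metric $g_0$ is negatively curved, $d\ell\ne0$, and the $g_0$--Hessian of $\ell$ is positive definite. Moreover,
\[
\ell(x_0)=0,\qquad\ell<0\quad\text{on }(D\cap\ov{\mathcal B})\setminus\{x_0\}.
\]
Fix concentric balls $E_0\Subset E_1\Subset E$. We may assume that $\ov{\mathcal B}\cap\ov E_1=\emptyset$. A \emph{central ball} will mean a $g_0$--ball with center $x_0$ that is relatively compact in $\mathcal B$.

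\emph{Step 1. For each central ball $B$ there is a central ball $U\Subset B$ such that $K$ extends to $\cU(W)\cup(U\times(X\setminus\ov B))$. The same holds with the variables interchanged.}

Let $\psi$ be a Morse function with its only global minimum at $x_0$ and all other critical points in $E_0$. Choose central balls $\Omega_1\Subset B_0\Subset B$ with $\max_{\ov B_0}\psi<\min_{X\setminus B}\psi$. Let $\Omega_2=X\setminus(\ov E_0\cup\ov B_0)$, and choose $\kappa$ so that $\psi_2=e^{\kappa\psi}$ is a weight on $\ov\Omega_2$. The maximum of $\psi_2$ over $X\setminus E_0$ is attained only on $\p E_0$. We can therefore choose $a<b$ with
\[
\max_{\ov B_0}\psi_2<a<\min_{X\setminus B}\psi_2,\qquad\max_D\psi_2<b<\max_{\p E_0}\psi_2.
\]
Let $\psi_1=\lambda\ell$ and $S=(D\times D)\cap\Omega$. On $S\cap\{\Phi\ge a\}$ we have $\psi_2(y)\ge a$ and $\ell(x)\ge-C/\lambda$, so this set is compact for large $\lambda$.

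For $U$ small, Proposition \ref{prop_cross} gives a solution on $U\times(\Omega_2\setminus\ov B)$. It agrees with $K$ near some point of $\{x_0\}\times(E_1\setminus\ov E_0)$, and hence on $U\times(E_1\setminus\ov E_0)$. Gluing yields a solution on $U\times(X\setminus\ov B)$. The intersection of this set with $\cU(W)$ is connected, so Lemma \ref{lem_ucp} completes the step.

\emph{Step 2. A radius of continuation.}
Fix $B$ and $U$ as in Step 1, and central balls $B'\Subset O\Subset U$. By Step 1, $K$ also extends to $(X\setminus\ov B')\times U'$ for a central ball $U'\Subset B'$. This set is disjoint from $U\times(X\setminus\ov B)$. Thus $K$ is now defined at all $(x,y)\in\cZ$ with $x\in U\setminus\ov B'$ and
\[
y\notin Y:=(D\cap\ov B)\setminus U'.
\]
There is $\delta>0$ such that $\ell\le-\delta$ on the compact set $Y$.

Let $r_{\mathcal B}$ be the radius of $\mathcal B$, and set
\[
g_t=e^{2(t\ell+\sigma_0)}g_0,\qquad\sigma_0=-\log\big(r_{\mathcal B}^2-d_{g_0}(x_0,\cdot)^2\big),\qquad t\ge1.
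\]
As $t\ell+\sigma_0$ is convex, \eqref{eq_sec} shows that $(\mathcal B,g_t)$ is negatively curved. It is also complete and simply connected. Hence its distance $d_t$ is convex on $\mathcal B\times\mathcal B$ and smooth off the diagonal, and its closed balls $\ov B_t(x,r)$ are compact, with connected complements in $X$. Put $d_t(x,y)=\infty$ for $y\notin\mathcal B$.

For $x\in U$, let $\varrho_t(x)$ be the infimum of the numbers $r>0$ with the following property: for some neighborhood $V\subset U$ of $x$, there is a solution on $\{(x',y):x'\in V,\ d_t(x',y)>r\}$ that agrees with $K$ on $V\times E_0$. The function $\varrho_t$ is finite and upper semicontinuous, and vanishes on $U\cap W$. By Lemma \ref{lem_ucp}, these solutions glue to a solution on
\[
\mathcal V_t=\{(x,y):x\in U,\ d_t(x,y)>\varrho_t(x)\}.
\]
If $x\in\p O\cap D$, then $x\in Y$, and $\varrho_t(x)$ is at most the $d_t$--diameter of $Y$. The $g_0$--geodesics between points of $Y$ stay in $\ov B\cap\{\ell\le-\delta\}$. Consequently, with $C$ independent of $t$,
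\begin{equation}\label{eq_rho}
\varrho_t\le Ce^{-t\delta}\quad\text{on }\p O.
\end{equation}

\emph{Step 3. The bound \eqref{eq_rho} holds on $O$.}
Suppose that it fails for some $t$, and let $\omega=d_t(x_0,\cdot)^2$. For small $\delta'>0$, the maximum $m$ of $\varrho_t+\delta'\omega$ over $\ov O$ is attained at a point $x_1\in O$ with $\varrho_t(x_1)>0$. Let
\[
F(x,y)=d_t(x,y)+\delta'\omega(x)-m.
\]
Then $\{x\in O,\ F>0\}\subset\mathcal V_t$. On the sphere $\{x=x_1,\ F=0\}$, both partial differentials of $F$ are nonzero if $\delta'$ is small.

The Hessian of $F$ is nonnegative. If it vanishes on a vector $(Z_1,Z_2)\ne0$, then $Z_1=0$ by the strict convexity of $\omega$. It follows that $Z_2$ is radial, so that $dF(Z_1,Z_2)\ne0$. Thus Lemma \ref{lem_Levi} applies at each point of the sphere. Restrict the local extensions to product neighborhoods in a collar of $\{F=0\}$. Each component of an overlap then meets $\{F>0\}$, so the extensions glue. Since the sphere is compact, this contradicts the definition of $\varrho_t(x_1)$.

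\emph{Step 4. Conclusion.}
Let $O'\Subset O$ be a central ball with $\ell>-\delta/2$ on its closure. For small $\eps>0$, consider the connected set $\{x\in O',\ d_{g_0}(x,y)>\eps\}$. On it $d_t\ge c_\eps e^{-t\delta/2}$, so by Step 3 it lies in $\mathcal V_t$ for large $t$. Letting $\eps\to0$ and using Lemma \ref{lem_ucp}, we get a solution on $(O'\times X)\cap\cZ$ that agrees with $K$ on $O'\times E_0$.

Each component of $((O'\cap W)\times X)\cap\cZ$ meets $O'\times E_0$. We therefore obtain a solution on $(W'\times X)\cap\cZ$, where $W'=W\cup O'$. After shrinking $O'$, the same argument with the variables interchanged gives a solution on $(X\times W')\cap\cZ$. The two agree on the connected set $(W'\times W')\cap\cZ$. Hence $K$ extends to $\cU(W')$, contradicting maximality.
\end{proof}

\section{A Gaussian estimate near the diagonal}\label{sec_Gauss}

Let $E_0\Subset E'\Subset E_1$ be concentric coordinate balls in $X$, and assume now that $g$ has negative sectional curvature on $X\setminus E_0$. Write $d=d_g(x,y)$ and $\rho=d^2/2$. Fix a small $r>0$, depending only on the geometry, and set
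\[
\cT=\{d<r\},\qquad\cT'=\{(x,y)\in\cT:x\notin\ov{E'}\}.
\]
The constants in this section depend only on the geometry, $p$, and $R$.

Subscripts $1,2$ on $\nabla$ and $\Delta$ refer to $x,y$. We identify $T_yX$ with $T_xX$ by parallel transport along the short geodesic, so that $\nabla_2\rho=-\nabla_1\rho$. Taylor expansion in normal coordinates gives
\begin{equation}\label{eq_Hess}
\nabla^2\rho=\begin{pmatrix}I&-I\\-I&I\end{pmatrix}+\cO(d^2),\qquad\nabla^3\rho=\cO(d),
\end{equation}
and the covariant derivative of the parallel transport is $\cO(d)$. On $\cT'$ we also have
\begin{equation}\label{eq_conv}
\nabla^2\rho(Z,Z)\ge|Z_1-Z_2|^2+cd^2(|Z_1^\perp|^2+|Z_2^\perp|^2),
\end{equation}
where $\perp$ denotes the component normal to the geodesic. Indeed, by the second variation formula the left hand side is at least $\int_0^1(|J'|^2+cd^2|J^\perp|^2)$, where $J$ is the Jacobi field with end values $Z_1,Z_2$. The field $J^\perp$ is the linear interpolation of $Z_1^\perp,Z_2^\perp$, up to a relative error $\cO(d^2)$.

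Let $\phi=\tau\rho$, and put
\[
A_j=e^{-\phi}\Delta_je^\phi,\qquad L_j=e^\phi P_je^{-\phi}=-A_j^*+q_j,\qquad\nabla_\pm=\tfrac12(\nabla_1\pm\nabla_2).
\]
For $v=(v_1,v_2)$, we write $v_\pm=v_1\pm v_2$ and $\Sigma=\sum_{j,k}\|A_jv_k\|^2$, and define
\begin{gather*}
\mathcal Lv=(L_1v_1+L_2v_2,\ L_2^*v_1-L_1^*v_2),\\
\cE(v)=\Sigma+\tau\|\nabla_+v\|^2+\tau\|d\,\nabla v\|^2+\tau^3\|d^2v\|^2+\tau^2\|v_+\|^2+\tau\|v\|^2,\\
\cE_0(v)=\|\nabla v\|^2+\tau^2\|d\,v\|^2+\tau\|v\|^2.
\end{gather*}
Here $d$ acts by multiplication. By \eqref{eq_energy} and the Cauchy--Schwarz inequality, for every $\delta>0$,
\begin{equation}\label{eq_E0}
\cE_0\le\delta\cE+C_\delta\tau\|v\|^2.
\end{equation}

\begin{prop}\label{prop_Gard}
For large $\tau$ and all $v\in H^2$ with compact support in $\cT'$,
\begin{gather}
\cE(v)\le C(\|\mathcal Lv\|^2+\tau\|v\|^2),\label{eq_Gard}\\
\|q_1(x)v\|^2+\|q_2(y)v\|^2\le C\tau^{2s-3}\cE(v).\label{eq_qv}
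\end{gather}
\end{prop}

\begin{proof}
Expanding $A_j$ gives $\|\Delta_jv\|^2\le C\tau\cE$, and hence $\|v\|_{H^2}^2\le C\tau\cE$. After a partition of unity in $x$, use the coordinates $x$ and $z=y-x$ in a common chart. Derivatives in $x$ at fixed $z$ are bounded by $C(|\nabla_+v|+d|\nabla v|)$, so $\|v\|^2_{L^2_zH^1_x}\le C\tau^{-1}\cE$. Interpolation in $x$, and \eqref{eq_q} for fixed $z$, prove \eqref{eq_qv}.

As $s<3/2$, it now suffices to prove \eqref{eq_Gard} for $q_1=q_2=0$ and real smooth $v$. In that case
\[
\|\mathcal Lv\|^2=\Sigma+\sum_j\big(\|A_j^*v_j\|^2-\|A_jv_j\|^2\big)+2([A_2,A_1^*]v_1,v_2).
\]
Let $Z_j=\nabla_jv_j-v_j\nabla_j\phi$. By \eqref{eq_comm}, \eqref{eq_Hess}, and an integration by parts,
\[
\|A_j^*v_j\|^2-\|A_jv_j\|^2=8\int\nabla_j^2\phi(Z_j,Z_j)-8n\tau^2\|v_j\|^2+\cO(\cE_0).
\]
Next, $[A_2,A_1]=0$ and $A_1-A_1^*=4\nabla_1\phi\cdot\nabla_1+2\Delta_1\phi$. With the indices $i$ and $l$ referring to orthonormal frames in $x$ and $y$, this gives
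\begin{align*}
[A_2,A_1^*]={}&-8\sum_{i,l}\phi_{il}(\nabla_l+\phi_l)(\nabla_i-\phi_i)-8\sum_{i,l}\phi_{il}^2\\
&+\cO(\tau d)\cdot\nabla+\cO(\tau^2d^2+\tau).
\end{align*}
The error terms are those containing third or fourth derivatives of $\phi$. Integrating by parts and adding, we get
\begin{equation}\label{eq_Q}
\|\mathcal Lv\|^2=\Sigma+8\tau\int\nabla^2\rho(Z,Z)-8n\tau^2\|v_+\|^2+\cO(\cE_0).
\end{equation}

We must compensate for the negative term. With $\zeta=\nabla_1\phi$,
\[
Z_1-Z_2=(\nabla_--\zeta)v_++\nabla_+v_-.
\]
Let $\mathcal I=\|\nabla_-v_+\|^2+\tau^2\|d\,v_+\|^2$. Since $\Delta_j\phi=n\tau+\cO(\tau d^2)$,
\begin{equation}\label{eq_I}
\|(\nabla_-\mp\zeta)v_+\|^2=\mathcal I\pm n\tau\|v_+\|^2+\cO(\cE_0/\tau).
\end{equation}
In particular,
\begin{equation}\label{eq_unc}
n\tau^2\|v_+\|^2\le\tau\mathcal I+C\cE_0.
\end{equation}
For the cross term, we write
\begin{align*}
((A_1-A_2)v_-,v_+)&=-2(\nabla_+v_-,(\nabla_--\zeta)v_+)-2((\nabla_-+\zeta)v_-,\nabla_+v_+)\\
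&=-4(\nabla_+v_-,(\nabla_--\zeta)v_+)+\cO(\cE_0/\tau).
\end{align*}
The second line follows by integration by parts. Its errors are $\cO(\int d|\nabla v||v|)$, from the derivative of parallel transport, and $\cO(\tau\|d\,v\|^2)$, from $\Delta_1\phi-\Delta_2\phi$. Also $\|(A_1-A_2)v_-\|\le2\Sigma^{1/2}$. Therefore \eqref{eq_conv}, \eqref{eq_Q}, and \eqref{eq_I} yield
\begin{align*}
\|\mathcal Lv\|^2+C\cE_0\ge{}&\Sigma+8\tau\mathcal I-8\tau\Sigma^{1/2}\|v_+\|\\
&+8\tau\|\nabla_+v_-\|^2+c\tau\sum_j\|d\,\nabla_j^\perp v_j\|^2.
\end{align*}
By \eqref{eq_unc},
\[
8\tau\Sigma^{1/2}\|v_+\|\le\tfrac45\Sigma+20\tau^2\|v_+\|^2\le\tfrac45\Sigma+\tfrac{20}n\tau\mathcal I+C\cE_0,
\]
and $20/n<8$ because $n\ge3$. Setting $\mathcal R=\|\mathcal Lv\|^2+\cE_0$, we conclude that
\[
\Sigma+\tau\mathcal I+\tau^2\|v_+\|^2+\tau\|\nabla_+v_-\|^2+\tau\sum_j\|d\,\nabla_j^\perp v_j\|^2\le C\mathcal R.
\]

It remains to bound the other terms of $\cE$. Applying \eqref{eq_energy} to $v_+$ gives $\tau\|\nabla v_+\|^2\le C\mathcal R$, and so $\tau\|\nabla_+v\|^2\le C\mathcal R$. By \eqref{eq_comm}, $\|A_j^*v_j\|^2\le\Sigma+C\tau\cE_0$. The formula for $A_j-A_j^*$ then gives $\tau\|\nabla_j\rho\cdot\nabla_jv_j\|^2\le C\mathcal R$, which controls the radial derivatives. Since $\nabla_1+\nabla_2=2\nabla_+$, we obtain $\tau\|d\,\nabla v\|^2\le C\mathcal R$. Finally,
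\[
(A_jv_j,d^2v_j)=\tau^2\|d^2v_j\|^2-\|d\,\nabla_jv_j\|^2+\cO(\cE_0/\tau),
\]
so $\tau^3\|d^2v\|^2\le C\mathcal R$. Thus $\cE\le C\mathcal R$, and \eqref{eq_E0} finishes the proof.
\end{proof}

We shall also use a scalar estimate, valid without any curvature assumption. For large $\tau$, each fixed $x$, and $u\in C_0^\infty(\cT)$,
\begin{equation}\label{eq_scalar}
\tau\|u\|_{L^2_y}+\tau^{1/2}\|\nabla_2u\|_{L^2_y}+\tau^{3/2}\|d\,u\|_{L^2_y}\le C\|L_2u\|_{L^2_y}.
\end{equation}
For $q_2=0$ this follows from \eqref{eq_comm}, the bound $\nabla_2^2\rho\ge g/2$, and the inequality $\int(\Delta_2\phi)|u|^2\le\int(|\nabla_2u|^2+\tau^2d^2|u|^2)$. Expanding $A_2^*$ and interpolating, we then get $\|u\|_{H^s_y}\le C\tau^{s-3/2}\|A_2^*u\|_{L^2_y}$, so $q_2$ is absorbed.

To dispose of the last term in \eqref{eq_Gard}, we use the following theorem. A symmetric tensor field is called conformal Killing if the trace free part of its symmetrized covariant derivative vanishes.

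\begin{thm}[\cite{DS}]\label{thm_DS}
On a connected Riemannian manifold of dimension at least two, a smooth trace free conformal Killing tensor field which vanishes on a hypersurface vanishes identically.
\end{thm}

Let $b=(b_1,b_2)\in L^2$ have compact support in $\cT$ and vanish for $x\in E_1$. Suppose that $\mu=P_1b_1+P_2b_2\in L^2$. Let $\mathcal A$ be the $L^2$ closure of
\[
\{b+(P_2F,-P_1F):F\in C_0^\infty(\cT)\}.
\]
Every $\beta\in\mathcal A$, extended by zero, satisfies $P_1\beta_1+P_2\beta_2=\mu$ on $X\times X$. Let $\beta^\tau$ minimize $\|e^{\tau\rho}\beta\|$ over $\mathcal A$, and denote the minimum by $m(\tau)$.

\begin{prop}\label{prop_min}
There is a constant $C_0$, independent of $b$, with the following property. If $\tau\ge C_0$ and $m(\tau)>C_0\tau^{-1/2}\|e^{\tau\rho}\mu\|$, then
\[
\|e^{\tau\rho}\beta^\tau\|^2_{L^2(\{d<r/2\})}\le\tfrac12m(\tau)^2.
\]
\end{prop}

\begin{proof}
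Otherwise there is a sequence of data $q_1,q_2,b,\tau$, with $\tau\to\infty$, for which $v=e^\phi\beta^\tau/m(\tau)$ satisfies
\[
\|v\|=1,\qquad\|v\|^2_{L^2(\{d<r/2\})}>\tfrac12,\qquad\|L_1v_1+L_2v_2\|=o(\tau^{1/2}).
\]
Minimality gives
\begin{equation}\label{eq_orth}
(v_1,L_2u)=(v_2,L_1u),\qquad u\in C_0^\infty(\cT),
\end{equation}
so the second component of $\mathcal Lv$ vanishes in $\cT$. The determinant of the principal symbol of $\mathcal L$ is $-|\xi_x|^4-|\xi_y|^4$, so $\mathcal L$ is elliptic. By \eqref{eq_q}, $v\in H^2_{\rm loc}(\cT)$. Interior estimates on balls of radius $1/\tau$ give, for $V'\Subset V\subset\cT$,
\begin{equation}\label{eq_int}
\tau^{-1}\|v\|_{H^2(V')}+\|\nabla v\|_{L^2(V')}\le C(1+\tau\|v\|_{L^2(V)}).
\end{equation}

\emph{Step 1. Smallness over $E_1$.}
For $U\subset E_1$, let $\|\cdot\|_U$ be the $L^2$ norm over $\cT\cap\{x\in U\}$. Over $E_1$, $v$ is the $L^2$ limit of a sequence $(L_2u_k,-L_1u_k)$ with $u_k\in C_0^\infty(\cT)$. Let $U'\Subset U''\Subset U$. Using \eqref{eq_scalar} and the Caccioppoli inequality
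\[
\|\nabla_1u\|_{U''}^2\le C\big(\|L_1u\|_U\|u\|_U+\tau^2\|d\,u\|_U^2+\|u\|_U^2\big),
\]
we get
\[
\limsup_{k\to\infty}\big(\|\nabla_1u_k\|_{U''}+\tau\|d\,u_k\|_U+\|u_k\|_U\big)\le C\tau^{-1/2}\|v\|_U.
\]
Take a real $\theta\in C_0^\infty(U'')$ equal to $1$ on $U'$, and put $u=\theta(x)^2u_k$ in \eqref{eq_orth}. Then
\[
\|v\|_{U'}^2\le\|\theta v\|^2=\lim_{k\to\infty}(v_2,[L_1,\theta^2]u_k)\le C\tau^{-1/2}\|v\|_U^2.
\]
By iteration, $\|v\|_U=\cO(\tau^{-\infty})$ for every $U\Subset E_1$.

\emph{Step 2. Localization.}
Let $\chi(x)$ vanish near $\ov{E'}$ and equal $1$ outside a compact subset of $E_1$. Let $\theta,\tilde\theta\in C_0^\infty(\cT)$, with $\theta=1$ on $\{d\le r/2\}$ and $\tilde\theta=1$ near $\supp\theta$. By Step 1 and \eqref{eq_int}, $\|\theta[\mathcal L,\chi]v\|=\cO(1)$. Since $d\ge r/2$ on $\supp\nabla\theta$, we have $\|[\mathcal L,\theta]\chi v\|^2\le C\tau^{-1}\cE(\tilde\theta\chi v)$. Hence
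\begin{equation}\label{eq_cut}
\|\mathcal L(\theta\chi v)\|^2\le o(\tau)+C\tau^{-1}\cE(\tilde\theta\chi v),
\end{equation}
and \eqref{eq_Gard} gives $\cE(\theta\chi v)\le C\tau+C\tau^{-1}\cE(\tilde\theta\chi v)$. By \eqref{eq_int}, $\cE(\tilde\theta\chi v)=\cO(\tau^4)$ for any such cutoff. Three iterations improve this to $\cO(\tau)$. In view of \eqref{eq_cut} and \eqref{eq_qv}, the function $w=\theta\chi v$ satisfies
\begin{equation}\label{eq_w}
\cE(w)=\cO(\tau),\quad\|A_1^*w_1+A_2^*w_2\|=o(\tau^{1/2}),\quad\|w\|^2\ge\tfrac12-o(1).
\end{equation}

\emph{Step 3. Passage to the limit.}
Let $\eps=\tau^{-1/2}$. On $TX$, define $\hat w(x,\xi)=\eps^{n/2}w(x,\exp_x\eps\xi)$ for $\eps|\xi|<r$, and $\hat w=0$ elsewhere. By \eqref{eq_w} and \eqref{eq_E0}, $\hat w$ is bounded in $H^1_{\rm loc}$, $|\xi|^2\hat w$ is bounded in $L^2$, and $\hat w_1+\hat w_2\to0$ in $L^2$. Along a subsequence, therefore,
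\[
\hat w\to e^{-|\xi|^2/2}(u,-u)\quad\text{in }L^2(TX),
\]
where $u\ne0$, and $u=0$ over $E'$. As $\tau^{-1}\|A_2w_1\|\to0$, we have $\Delta_\xi u=0$. Expand $u=\sum_{k\ge0}u_k$ in homogeneous harmonic polynomials in $\xi$. We identify $u_k$ with a trace free symmetric $k$--tensor field of class $L^2$.

Let $\omega(x,\xi)$ be smooth on $TX$, and a homogeneous harmonic polynomial of degree $k+1$ in $\xi$. Put $F(x,y)=\omega(x,\xi)$ with $\xi=\eps^{-1}\exp_x^{-1}y$. In normal coordinates, $\exp_x^{-1}y-(y-x)$ vanishes to third order at the origin. Computing at $x=0$, we find
\[
\Delta_1F=-2\eps^{-1}\operatorname{div}\omega+\cO(|\xi|^{k+1}),\qquad\Delta_2F=\cO(|\xi|^{k+1}),
\]
where $\operatorname{div}\omega=\sum_i\nabla_{x_i}\p_{\xi_i}\omega$ is harmonic of degree $k$. Integrate $A_1^*w_1+A_2^*w_2$ against $\eps^{1-n/2}e^{-\phi}F$, whose $L^2$ norm is $\cO(\eps)$. By \eqref{eq_w}, we obtain in the limit
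\[
0=\int_{TX}e^{-|\xi|^2}u\operatorname{div}\omega=\int_{TX}e^{-|\xi|^2}u_k\operatorname{div}\omega.
\]
This is the weak form of the conformal Killing equation for $u_k$. The equation has injective symbol, since $|\xi|^2$ cannot divide the product of a nonzero linear form and a nonzero harmonic polynomial when $n\ge3$. Hence $u_k$ is smooth. It vanishes on $E'$, so $u_k=0$ by Theorem \ref{thm_DS}. Thus $u=0$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm_4}}\label{sec_4}

Write $\eta=e^{-1/h}$. If the theorem fails, there is a sequence of data $q_1,q_2,f,h$ satisfying its hypotheses, with
\begin{equation}\label{eq_contra}
h^{-1/4}\|f\|_{-2}\to\infty.
\end{equation}
Since $\|f\|_{-2}$ is bounded, $h\to0$.

Embed $M$ in a closed connected manifold $X$ of the same dimension, and extend $g$ smoothly. Fix concentric coordinate balls $E_0\Subset E'\Subset E_1\Subset E\Subset X\setminus M$. Apply Lemma \ref{lem_conf} to a function whose critical points all lie in $E_0$. This gives a metric $\tilde g=e^{2\sigma}g$ that is negatively curved on $X\setminus E_0$. If we pass to $\tilde g$ and write $u_j=e^{(n-2)\sigma/2}\tilde u_j$, then $f$ becomes $e^{-2\sigma}f$, and $q_j$ becomes $e^{-2\sigma}q_j$ plus a fixed smooth function. Only constants are affected, so we assume that $g=\tilde g$.

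Extend $f$ by zero. Pass to a subsequence and extend $q_j$ as in Lemma \ref{lem_Green}, and let $G_j$ be the Green function of $P_j$ on $X$. The family
\[
\alpha(x,y)=f(x)G_2(x,y)
\]
is bounded in $H^{0,2}_{\rm loc}$, and satisfies $P_2\alpha=0$, both on $\cZ$ and on $X\times E$. For $y\in E$, an exact solution in the sense of Section \ref{sec_cont} is given by
\[
(P_1^{-1}\alpha)(x,y)=\int_MG_1(x,z)f(z)G_2(z,y)\,dV_g(z).
\]
For $x\in E$, the zero function is a solution. When $x,y\in E$, the two Green functions are bounded solutions on $M$, with uniformly bounded $H^2(M)$ norms. The integral is then $\cO(e^{-1/h})$ by \eqref{eq_hyp}. Thus we have a solution on $\cU(E)$. By Theorem \ref{thm_cont}, it extends to a solution $K$ on $\cZ$. After a negligible change, $K=0$ for $x\in E_1$.

Let $\chi\in C^\infty(\mathbb R)$ vanish on $(-\infty,1/2]$ and equal $1$ on $[1,\infty)$, and write $\chi_t=\chi(d/t)$. With $\eps=h^{1/2}$, set
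\[
b_1=(1-\chi_{r/5})P_2(\chi_{r/10}K),\qquad b_2=(1-\chi_{r/5})\big(\chi_\eps\alpha-P_1(\chi_{r/10}K)\big).
\]
Then $b$ is supported in $\{d\le r/5\}$, vanishes for $x\in E_1$, and satisfies $\|b\|\le C\eps^{-n}$. Moreover,
\[
\mu:=P_1b_1+P_2b_2=P_2(\chi_\eps\alpha)+\cO_{L^2}(e^{-c/h}),
\]
because the commutators with $\chi_{r/5}$ act on negligible families. The function $P_2(\chi_\eps\alpha)=-f(x)[\Delta_2,\chi_\eps]G_2$ is supported in $\{d\le\eps\}$. By \eqref{eq_G} and Caccioppoli's inequality, its $L^2$ norm is $\cO(\eps^{-n/2})$. Thus, for a small fixed $\gamma>0$,
\[
\|e^{\tau\rho}\mu\|\le C\eps^{-n/2},\qquad\tau\in I_h:=[\gamma/h,2\gamma/h].
\]
Choose $C_1\ge1$ so that $C_0\tau^{-1/2}\|e^{\tau\rho}\mu\|\le C_1\eps^{1-n/2}$ on $I_h$.

We claim that for small $h$ there is $\tau\in I_h$ with
\begin{equation}\label{eq_m}
m(\tau)\le C_1\eps^{1-n/2}.
\end{equation}
If not, Proposition \ref{prop_min} applies at every $\tau\in I_h$. Using $\beta^\tau$ as a competitor at $\tau'<\tau$, we get
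\[
m(\tau')^2\le\tfrac12\big(1+e^{-(\tau-\tau')r^2/4}\big)m(\tau)^2.
\]
Multiply these inequalities over a partition of $I_h$ and let the mesh tend to $0$. Since $b\in\mathcal A$, this gives
\[
1\le m(\gamma/h)\le e^{-\frac{\gamma r^2}{16h}}m(2\gamma/h)\le C\eps^{-n}e^{-\frac{\gamma r^2}{16h}}e^{\frac{\gamma r^2}{25h}},
\]
which is false for small $h$. The claim follows.

Fix $\tau$ as in \eqref{eq_m}. Let $a\in C^\infty(X)$, viewed as a function of $x$. Then
\[
\Big|\iint\mu a\Big|=\Big|\iint\big(\beta^\tau_1P_1a+\beta^\tau_2q_2(y)a(x)\big)\Big|\le Cm(\tau)\tau^{-n/4}\|a\|_{H^2}\le C\eps\|a\|_{H^2}.
\]
For the term with $q_2$, we used \eqref{eq_q} at fixed $z=y-x$ in local coordinates, and then integrated the Gaussian in $z$. On the other hand, $P_21=q_2$ implies that $\int G_2(x,y)q_2(y)\,dV_g(y)=1$. By \eqref{eq_G} and H\"older's inequality,
\[
\int P_2(\chi_\eps\alpha)\,dV_g(y)=f(x)\int q_2\chi_\eps G_2\,dV_g(y)=f(x)\big(1+\cO(\eps^{2-s})\big),
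\]
uniformly in $x$. As $2-s>1/2$, we obtain $|\int fa|\le C\eps^{1/2}\|a\|_{H^2(X)}$. Using a bounded extension operator from $H^2(M)$ to $H^2(X)$, we conclude that $\|f\|_{-2}\le Ch^{1/4}$ along the subsequence. This contradicts \eqref{eq_contra} and proves the estimate. The density statement follows by letting $\eta\to0$. \qed

\section{Proofs of Theorems \ref{thm_1}, \ref{thm_2}, and \ref{thm_3}}\label{sec_5}

For $H^1$ solutions of $(-\Delta+q_j)u_j=0$ we have the identity
\begin{equation}\label{eq_Al}
\int_M(q_1-q_2)u_1u_2\,dV_g=\langle(\Lambda_{g,q_1}-\Lambda_{g,q_2})(u_1|_{\p M}),u_2|_{\p M}\rangle.
\end{equation}
Since $p>2$, Theorem \ref{thm_3} follows by applying Theorem \ref{thm_4} to a small constant multiple of $q_1-q_2$.

We turn to Theorem \ref{thm_2}. Define the Sobolev norms on $\p M$ by means of $\Delta_{\p M}$. For each $N$, divide $M$ into finitely many cells of positive volume and diameter at most $2^{-N}$. Let $\mathcal Q_N$ be the set of functions $\tilde q$ such that
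\begin{itemize}
\item[(i)] $\tilde q$ is constant on each cell, with values in $2^{-N}(\mathbb Z+i\mathbb Z)$,
\item[(ii)] $\|\tilde q\|_{L^p}\le N$, and $0$ is not a Dirichlet eigenvalue of $-\Delta+\tilde q$.
\end{itemize}
This set is finite and contains $0$. Neither it nor the maps $\Lambda_{g,\tilde q}$ depend on the unknown potential. We take for $q_N$ any element of $\mathcal Q_N$ that minimizes
\begin{equation}\label{eq_rule}
J_N(\tilde q)=\|\tilde q\|_{L^p}+\|\Lambda_{g,\tilde q}\|_*+N\|\pi_N\Lambda_{g,\tilde q}\pi_N-\pi_N\Lambda_{g,q}\pi_N\|_*.
\end{equation}

We first show that $J_N(q_N)$ is bounded. Let $q^\sharp$ be obtained by averaging $q$ over each cell and rounding to the lattice in (i). Then $\|q^\sharp\|_{L^p}\le C$, and $|\int(q^\sharp-q)w|\le C2^{-N}\|w\|_{C^1}$ for $w\in C^1(M)$. Let $u,v$ lie in the unit ball of $H^1(M)$, and let $u_\delta,v_\delta$ be their mollifications at scale $\delta$, after extension to $X$. Since $H^{s/2}\subset L^{2p'}$, where $1/p+1/p'=1$, and $1-s/2>1/4$, we have
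\[
\|uv-u_\delta v_\delta\|_{L^{p'}}\le C\delta^{1/4},\qquad\|u_\delta v_\delta\|_{C^1}\le C\delta^{-n}.
\]
Taking $\delta=N^{-4}$ gives $|\int(q^\sharp-q)uv|\le C/N$. A Neumann series now shows that, for large $N$, we have $q^\sharp\in\mathcal Q_N$ and $\|\Lambda_{g,q^\sharp}-\Lambda_{g,q}\|_*\le C/N$. Thus $J_N(q_N)\le J_N(q^\sharp)\le C$.

It follows that $\|q_N\|_{L^p}\le C$, and that $T=\Lambda_{g,q_N}-\Lambda_{g,q}$ satisfies $\|T\|_*\le C$ and $\|\pi_NT\pi_N\|_*\le C/N$. The norm of $1-\pi_N:H^{3/2}(\p M)\to H^{1/2}(\p M)$ is at most $1/N$. So \eqref{eq_Al} and the trace theorem give
\[
\Big|\int_M(q_N-q)u_1u_2\,dV_g\Big|\le\frac CN\|u_1\|_{H^2(M)}\|u_2\|_{H^2(M)}
\]
for all $H^2$ solutions with the potentials $q_N$ and $q$. Theorem \ref{thm_4} yields $\|q_N-q\|_{-2}\le C(\log N)^{-1/4}$. An error of norm $1/N$ in the measured matrix changes $J_N$ by at most $1$, which does not affect the argument. This proves Theorem \ref{thm_2}.

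Finally, we deduce Theorem \ref{thm_1} by the reduction used in \cite{KSU} and \cite{FKOU}. Let $a=c^{(n-2)/4}$ and $q=a^{-1}\Delta_ga$. A function $u$ is harmonic for $cg$ exactly when $(-\Delta_g+q)(au)=0$. Hence $0$ is not a Dirichlet eigenvalue of $-\Delta_g+q$, and
\begin{equation}\label{eq_DN}
\Lambda_{g,q}=ac^{1/2}\Lambda_{cg,0}\,a^{-1}+a^{-1}\p_\nu a,
\end{equation}
where $\nu$ is the outer unit normal for $g$. By Lemma \ref{lem_bdry}, the right hand side can be computed from $\Lambda_{cg,0}$. Theorem \ref{thm_2} gives $q$. Then $a$ is the unique solution of $(-\Delta_g+q)a=0$ with the known boundary value, and $c=a^{4/(n-2)}$. \qed

\appendix

\section{Green functions and boundary reconstruction}\label{app}

\begin{lem}\label{lem_Green}
Let $(q_h)$ be a bounded sequence in $L^p(M)$, $p>2n/3$, extended by zero to $X$. There are a subsequence and a function $V\in C_0^\infty(X\setminus M)$ such that the operators $P=-\Delta+q_h+V:H^1(X)\to H^{-1}(X)$ have uniformly bounded inverses. The kernel $G$ of $P^{-1}$ is symmetric and satisfies, uniformly in $h$,
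\begin{equation}\label{eq_G}
|G(x,y)|\le Cd(x,y)^{2-n}.
\end{equation}
\end{lem}

\begin{proof}
Pass to a subsequence converging weakly in $L^p$ to some $q_\infty$. The embedding $H^1\subset L^{2p'}$ is compact, so $q_h\to q_\infty$ in the norm of operators from $H^1$ to $H^{-1}$. It is therefore enough to make $P_\infty=-\Delta+q_\infty+V$ invertible. This operator is Fredholm of index zero, and symmetric for the bilinear pairing.

Choose a complex valued $V$ for which the kernel of $P_\infty$ has least dimension, and suppose that the kernel contains $u\ne0$. Unique continuation, which follows from \eqref{eq_Carl}, gives $V'\in C_0^\infty(X\setminus M)$ with $\int V'u^2\ne0$. For small $z$, the kernel of $P_\infty+zV'$ has the same dimension, so it contains elements $u_z$ with $u_z\to u$ as $z\to0$. But then
\[
0=\langle(P_\infty+zV')u_z,u\rangle=z\int V'u_zu,
\]
which is impossible for small $z\ne0$. Hence $P_\infty$ is invertible.

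The symmetry of $G$ follows from that of $P$. Since $p>n/2$, a solution of $Pu=0$ in a small ball $B(x,t)$ satisfies
\[
|u(x)|\le Ct^{1-n/2}\|u\|_{L^{2n/(n-2)}(B(x,t))}.
\]
Also, $P^{-1}:L^{2n/(n+2)}\to L^{2n/(n-2)}$ is uniformly bounded. Let $t$ be a small multiple of $d(x,y)$, and apply these two facts to sources supported in $B(y,t)$. By duality, $\|G(x,\cdot)\|_{L^{2n/(n-2)}(B(y,t))}\le Ct^{1-n/2}$. The local bound at $y$ now gives \eqref{eq_G}.
\end{proof}

\begin{lem}\label{lem_bdry}
The boundary values of $c$ and of $a^{-1}\p_\nu a$, where $a=c^{(n-2)/4}$, are given by explicit limits in terms of $\Lambda_{cg,0}$.
\end{lem}

\begin{proof}
Let $\theta$ be a smooth function supported in a chart of $\p M$ with first coordinate $x_1$. The map $\Lambda_{cg,0}$ is a pseudodifferential operator with principal symbol $c^{-1/2}|\xi|_g$, see \cite{LU}. Therefore $c|_{\p M}$ is found from
\[
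c^{-1/2}|dx_1|_g\,\theta=\lim_{\lambda\to\infty}\lambda^{-1}e^{-i\lambda x_1}\Lambda_{cg,0}(e^{i\lambda x_1}\theta).
\]
The operator $B=\Lambda_{g,0}-ac^{1/2}\Lambda_{cg,0}\,a^{-1}$ is then known. By \eqref{eq_DN}, it equals $a^{-1}\p_\nu a-(\Lambda_{g,q}-\Lambda_{g,0})$. The difference $\Lambda_{g,q}-\Lambda_{g,0}$ is bounded from $H^{-1/2}(\p M)$ to $H^{1/2}(\p M)$, see \cite[Section 2]{FKOU}, and so it is compact on $L^2(\p M)$. Hence, in $L^2(\p M)$,
\[
(a^{-1}\p_\nu a)\,\theta=\lim_{\lambda\to\infty}e^{-i\lambda x_1}B(e^{i\lambda x_1}\theta).\qedhere
\]
\end{proof}

\end{document}
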